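\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\RR}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\bu}{\mathbf u}
\newcommand{\bn}{\mathbf n}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{\bf The speed of convection triggered by a localised disturbance in the Rayleigh--B\'enard problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how fast convection spreads in a fluid layer heated from below. The
model is the two-dimensional Boussinesq system with stress-free walls, at any
Prandtl number, with a Rayleigh number slightly above the critical one. For
compactly supported data of arbitrary size, under an explicit generic condition
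that every hot spot satisfies, the speed is exactly the one predicted by marginal
stability. The proof follows a branch of exponential waves from the real tail
created by the pressure to the complex waves at the critical wave number.
\end{abstract}

\section{Introduction}

In 1916, Rayleigh \cite{Ra} explained the onset of convection in a horizontal
layer of fluid heated from below. In two dimensions the layer is the strip
$S:=\RR\times(0,\pi)$, with coordinates $(x,z)$. We write
$\bu=(-\partial_z\psi,\partial_x\psi)$ for the velocity, $\omega=\Delta\psi$ for
the vorticity, and $\theta$ for the deviation of the temperature from the
conduction profile. The walls are stress-free and have fixed temperatures.
Setting $J(\psi,f):=\bu\cdot\nabla f$, the Boussinesq equations are
\begin{equation}\label{RB}
\begin{cases}
\partial_t\omega-P\Delta\omega=PR\,\partial_x\theta-J(\psi,\omega), & (x,z)\in S,\ t>0\\
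\partial_t\theta-\Delta\theta=\partial_x\psi-J(\psi,\theta), & (x,z)\in S,\ t>0\\
\psi=\omega=\theta=0, & z\in\{0,\pi\},\ t>0.
\end{cases}
\end{equation}
Here $P>0$ is the Prandtl number and $\pi^4R$ is the Rayleigh number. The initial
data $\psi_0,\theta_0$ will always be in $C^\infty_c(S)$. After odd reflection in
$z$, the classical energy and enstrophy estimates give a unique global solution,
which is continuous in time with values in every Sobolev space.

The rest state is unstable when $R>R_c:=27/4$. A localised disturbance is then
expected to generate convection rolls, which invade the layer behind two fronts.
The marginal stability conjecture \cite{DL,vS} predicts that these fronts move at
the spreading speed $c_*$ of the linearised system. This speed is defined in
Section~\ref{sec:waves} and satisfies
\begin{equation}\label{cexp}
c_*=\frac{4\sqrt2}{3}\,\frac{P}{1+P}\,\sqrt{R-R_c}+O\big((R-R_c)^{3/2}\big).
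\end{equation}
Convection near onset is one of the standard tests of the conjecture; see the
experiment of Fineberg and Steinberg \cite{FS} and its discussion in
\cite{KSS,vS}. To our knowledge, the prediction has not been proved for
\eqref{RB}, or for any other system of Navier--Stokes type.

Our purpose is to prove it near onset. For $\delta>0$, let
$$I_\delta(t):=\{x\in\RR\ :\ |\bu(\tau,x,z)|\geq\delta\text{ for some }\tau\leq t,\ z\in(0,\pi)\}$$
be the part of the layer that convection has reached by time $t$. The simplest
case of our result is the following.

\begin{theorem}\label{thm:intro}
For every $P>0$ there is $R_1>R_c$ such that, for $R\in(R_c,R_1)$, the following
holds with some $\delta>0$ depending only on $P$ and $R$. If the fluid is
initially at rest and $\theta_0\geq0$, $\theta_0\not\equiv0$, then
$$\forall c>c_*,\quad \lim_{t\to+\infty}\,\sup_{|x|\geq ct,\ 0<z<\pi}\big(|\bu|+|\theta|\big)=0,$$
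and $\frac1tI_\delta(t)$ converges to $[-c_*,c_*]$ in Hausdorff distance as
$t\to+\infty$.
\end{theorem}

\noindent The disturbance is not assumed to be small or close to a front, and the
speed is $c_*$ itself, not only the leading term in \eqref{cexp}.

Section~\ref{sec:main} gives the statement for general data and relates it to
earlier work. Section~\ref{sec:waves} is about the exponential waves of the
linearised system. In Section~\ref{sec:energy} we build a weighted energy, which
gives the upper bound. Section~\ref{sec:small} shows that exponential smallness
propagates through any region where the solution is small. The lower bound is
derived in Section~\ref{sec:spreading}. The appendix contains the a priori
estimates.

\section{Statement of results and discussion}\label{sec:main}

\subsection{The main result}

With the initial datum we associate the two numbers
$$m_\pm:=\int_S e^{\pm x}\sin z\,\big(PR\,\partial_x\theta_0-J(\psi_0,\Delta\psi_0)\big)\,dx\,dz.$$
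The decay rate $\eta_*>0$ below is defined together with $c_*$ in \eqref{cstar}.

\begin{theorem}\label{thm:main}
For every $P>0$ there is $R_1>R_c$ such that, for $R\in(R_c,R_1)$, there is
$\delta=\delta(P,R)>0$ for which every solution of \eqref{RB} with
$\psi_0,\theta_0\in C_c^\infty(S)$ has the following properties.
\begin{enumerate}
\item[(i)] {\em(Upper bound).} For some constant $C$, depending on the datum,
$$|\bu|+|\theta|\leq Ce^{-\eta_*(|x|-c_*t)}\quad\text{in }[0,+\infty)\times S.$$
\item[(ii)] {\em(Lower bound).} If $m_+\neq0$, then for every $\rho>0$ and every
sufficiently large $T$ there is a point $(t,x,z)$ such that
$$|t-T|+|x-c_*T|\leq\rho T,\qquad |\bu(t,x,z)|\geq\delta.$$
If $m_-\neq0$, the same holds with $-c_*$ in place of $c_*$.
\item[(iii)] {\em(Expansion).} If $m_+m_-\neq0$, then
$\frac1tI_\delta(t)\to[-c_*,c_*]$ in Hausdorff distance.
\end{enumerate}
\end{theorem}

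If $\psi_0=0$, then $m_\pm=\mp PR\int_Se^{\pm x}\theta_0\sin z$. Thus
Theorem~\ref{thm:intro} is a particular case, and cold spots are covered as well.
In general $m_+m_-$ is a nonzero polynomial functional of the datum, so the
condition in (iii) is open and dense.

Some condition is necessary. Sine series in $z$ with only even modes are
preserved by \eqref{RB}. They describe two stacked layers of half the depth, and
for $R<16R_c$ their energy decays exponentially.

\subsection{Discussion and comments}

For the Fisher--KPP equation, the spreading speed is obtained from the maximum
principle \cite{AW}. Without it, selection of the marginally stable front has been
proved for rigidly moving fronts by Avery and Scheel \cite{AS} and Avery
\cite{Av1,Av2}, and for pushed pattern-forming fronts of the FitzHugh--Nagumo
system by Avery, Carter and de Rijk \cite{ACR}. These theorems concern suitable
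classes of steep data close to a given front. A convection front is pulled, and it
is time-periodic in its own frame. The review \cite{AHS} describes this case as
open even for the Swift--Hohenberg model of convection. For that model, Collet and
Eckmann \cite{CE} bounded the speed from above, and Eckmann and Schneider
\cite{ES} proved the stability of fronts faster than the linear speed. For the
Navier--Stokes equations, modulated fronts were constructed in the Taylor--Couette
problem by Haragus and Schneider \cite{HS}; their existence does not tell which
speed is selected.

Our lower bound uses complex exponential waves, as does that of Berestycki, Roquejoffre and Rossi
\cite{BRR}, who studied Fisher--KPP invasions along a line with fast diffusion.
In their work the line imposes on the population an exponential tail that it would
not otherwise have. The corresponding real exponential waves merge at a threshold
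and become complex, and the complex waves rule out slow propagation. In
\eqref{RB} the part of the line is played by the pressure. Although the datum is
compactly supported, the initial acceleration satisfies
$$\partial_t\psi(0,x,z)=-\frac{m_+}{\pi}\,e^{-x}\sin z+O(e^{-2x})\quad\text{as }x\to+\infty.$$
So $m_+\neq0$ means that this tail is present. The linearised system has real
exponential waves with decay rate close to $1$ and very large growth rate. When
the growth rate is lowered, they merge with other real waves and become complex.
We show in Lemma~\ref{lem:branch} that the complex branch leads all the way to the
critical rolls.

In \cite{BRR} the complex waves are truncated to produce subsolutions. This is not
possible here, and we use them as test functions instead. The amplitude of the
solution on a wave is then a holomorphic function along the branch. It is nonzero
at the pressure tail, so it cannot vanish identically near the marginal wave. The
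integral formula for this amplitude is analogous to the exact relation found by
J.~Berestycki, Brunet and Derrida \cite{BBD} for the Fisher--KPP equation. To pass
from the exponentially small leading edge to an amplitude $\delta$, we combine a
sliding argument with a Carleman estimate, which is derived from Tr\`eves'
identity and the usual convexification of the weight \cite{Ho}.

The upper bound uses exponentially weighted norms, as in \cite{CE}. The difficulty
is that the nonlinearity of \eqref{RB} has no sign: it transports energy, possibly
towards the leading edge. We recover a sign from the fact that rolls carry heat
upwards, which reduces the temperature gradient that drives them.

Let us also say what is not proved. We do not treat rigid walls, three dimensions
or large Rayleigh numbers. The lower bound locates the front in space and time up
to $o(T)$. It gives neither convergence to a modulated front nor a description of
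the wake.

\section{Exponential waves for the linearised system}\label{sec:waves}

From now on $P$ is fixed and $R=R_c+\e^2\leq7$, with $\e>0$ small depending on
$P$. We set
$$d:=\frac P{1+P},\qquad\kappa:=\frac P{(1+P)^2}\leq\frac14,\qquad k_c:=\frac1{\sqrt2}.$$
The linearisation of \eqref{RB} has a solution proportional to
$e^{\lambda t-\zeta x}\sin nz$, with $\zeta=\eta+ik$ and $\zeta^2\neq n^2$, if and
only if
\begin{equation}\label{disp}
F_n(\lambda,\zeta):=q(\lambda+q)(\lambda+Pq)+PR\zeta^2=0,\qquad q:=n^2-\zeta^2.
\end{equation}
For $n=1$ and $\lambda=d\mu$ we have
\begin{equation}\label{cubic}
\frac{F_1}P=q^3+\mu q^2+(\kappa\mu^2-R)q+R
=\Big(q-\frac32\Big)^2(q+3)+\mu q^2+\kappa\mu^2q-\e^2(q-1).
\end{equation}

\subsection{The critical speed}\label{sec:crit}

For $\e=\eta=0$ the roots $\lambda$ of \eqref{disp} are real. They are negative,
except for a simple zero root when $n=1$ and $k=\pm k_c$, and they tend to
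$-\infty$ with $n+|k|$. By \eqref{cubic}, the root near $\zeta=ik_c$ extends to an
analytic function
$$\lambda(\zeta)=d\Big(\frac29\e^2+4(\zeta-ik_c)^2\Big)
+O\big(\e^4+\e^2|\zeta-ik_c|+|\zeta-ik_c|^3\big).$$
Hence there are $\eta_0\in(0,1/2)$ and an interval $K$ around $k_c$ with the
following properties, for $|\eta|\leq\eta_0$ and small $\e$. Up to complex
conjugation, every root with nonnegative real part is $\lambda(\eta+ik)$ for some
$k\in K$. The function $k\mapsto\Re\lambda(\eta+ik)$ is strictly concave on $K$,
and has an interior maximum $\Lambda(\eta)$ at a point $k(\eta)$.

The function $\Lambda$ is smooth and even. It is strictly convex, because
$\Lambda''=|\lambda''|^2/\Re\lambda''$. It satisfies
$\Lambda(\eta)=d(\frac29\e^2+4\eta^2)+O(\e^4+\eta^4)$. We define
\begin{equation}\label{cstar}
c_*:=\min_{0<\eta\leq\eta_0}\frac{\Lambda(\eta)}\eta=\frac{\Lambda(\eta_*)}{\eta_*}=\Lambda'(\eta_*).
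\end{equation}
The minimiser $\eta_*$ is unique and of order $\e$, the quotient
$\Lambda(\eta)/\eta$ is strictly increasing on $[\eta_*,\eta_0]$, and
\eqref{cexp} follows. Set $k_*:=k(\eta_*)=k_c+O(\e)$, $\zeta_*:=\eta_*+ik_*$ and
$\Lambda_*:=c_*\eta_*$. Then $\lambda'(\zeta_*)=c_*$ and
$\Re(\lambda(\zeta_*)-c_*\zeta_*)=0$, which are the equations of marginal
stability.

We also need a bound for larger decay rates. For $0\leq\eta<1$, let
$\overline\Lambda(\eta)$ be the supremum of $(\Re\lambda)^+$ over all $n,k$ and
all roots of \eqref{disp}. It equals $\Lambda(\eta)$ when $\eta\leq\eta_0$.

\begin{lemma}\label{lem:crude}
If $n\geq2$ and $0\leq\eta<1$, the roots of \eqref{disp} have negative real part.
Moreover $\overline\Lambda(\eta)\leq d(11\eta^2+2\e^2)$ for $0\leq\eta\leq1/2$.
\end{lemma}

\begin{proof}
Let $a:=\Re q=n^2-\eta^2+k^2>0$, and suppose that $\Re\lambda=d\mu\geq0$. Bounding
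each factor in \eqref{disp} from below by its real part, we get
$$a^3+\mu a^2\leq R(\eta^2+k^2).$$
This is impossible for $n\geq2$, since $(3+k^2)^3>7(1+k^2)$. For $n=1$ and
$\eta\leq1/2$ we have $\eta^2+k^2=a-1+2\eta^2\leq a$, so that
$$\Big[\Big(a-\frac32\Big)^2(a+3)+\eta^2\Big(11a^2-\frac{27}2\Big)\Big]+(\mu-11\eta^2)a^2\leq\e^2a.$$
The bracket is affine in $\eta^2$ and nonnegative at $\eta=0$. At $\eta=1/2$,
since $a^3\geq2a^2-a$, it is at least
$\frac{19}4a^2-\frac{31}4a+\frac{27}8>0$. Thus
$\mu-11\eta^2\leq\e^2/a\leq2\e^2$.
\end{proof}

\subsection{From the real waves to the complex ones}

\begin{lemma}\label{lem:branch}
Let $R=R_c$. There is a continuous curve $[0,+\infty)\ni\mu\mapsto\zeta(\mu)$ in
$\{\Im\zeta\geq0\}\setminus\{1\}$, with $\zeta(0)=ik_c$, such that $d\mu$ is a
simple root of $F_1(\cdot,\zeta(\mu))$ and
\begin{equation}\label{branch}
\forall\mu>0,\qquad0<\Re\zeta(\mu)<\frac32,\qquad4\big(\Re\zeta(\mu)\big)^2\leq\mu.
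\end{equation}
For large $\mu$, $\zeta(\mu)$ is real and larger than $1$, and it tends to $1$ as
$\mu\to+\infty$.
\end{lemma}

\begin{proof}
We regard \eqref{cubic} as a cubic polynomial in $q$. It vanishes at $q=-r$ if and
only if
\begin{equation}\label{r}
r^2-\mu r+\kappa\mu^2=R_c(1+1/r).
\end{equation}
For $r>\mu/2$ the left-hand side increases from a nonpositive value and the
right-hand side decreases. So there is a unique solution $r>\mu/2$, and it is
continuous in $\mu$. Since $\kappa\leq1/4$,
\begin{equation}\label{r2}
\mu/2\leq r-\sqrt{R_c(1+1/r)},\qquad\text{whence}\quad r\geq3.
\end{equation}
The two other roots satisfy $q_1+q_2=r-\mu$ and $q_1q_2=R_c/r$. For $\mu>0$ the
cubic is positive on $[0,+\infty)$, so they are either complex conjugate or both
negative. We choose $\Im q_1<0$ in the first case and $|q_1|\leq|q_2|$ in the
second. Let $\zeta_j$ be the square root of $1-q_j$ with positive real part. Then
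$\zeta(\mu):=\zeta_1$ is continuous and tends to $ik_c$ as $\mu\to0$.

Evaluating the cubic at $q=1$ and using \eqref{r2}, we find
$$\zeta_1\zeta_2=\sqrt{\frac{1+\mu+\kappa\mu^2}{1+r}}\leq\frac{1+\mu/2}{\sqrt{1+r}}
\leq\sqrt{1+r}-\sqrt{\frac{R_c}r}\leq\frac r2-1.$$
The last inequality is an equality at $r=3$, and the derivative of its left-hand
side is at most $1/2$ for $r\geq3$. Consequently
$$4(\Re\zeta_1)^2\leq(\zeta_1+\zeta_2)^2=2-r+\mu+2\zeta_1\zeta_2\leq\mu.$$
Next, $|q_1|^2\leq R_c/r$ and $2(\Re\zeta_1)^2=|1-q_1|+1-\Re q_1$. If
$\Re q_1\geq0$, this gives $(\Re\zeta_1)^2\leq7/4$. If $\Re q_1<0$, then $\mu>r$,
and \eqref{r2} yields $r>2\sqrt{R_c}>5$. Hence $|q_1|<5/4$ and
$(\Re\zeta_1)^2<9/4$. This proves \eqref{branch}.

If $\lambda=d\mu>0$ were a double root, we would have $2\lambda=-(1+P)q_1$. Then
$q_1<0$ and $(\lambda+q_1)(\lambda+Pq_1)=-(1-P)^2q_1^2/4\leq0$, whereas by
\eqref{disp} this product equals $PR_c(1-1/q_1)>0$. Finally, \eqref{r} gives
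$r\leq\mu+3$ and $r(\mu-r)\geq\kappa\mu^2-9$. So $q_1+q_2\to-\infty$ and
$q_1q_2\to0$ as $\mu\to+\infty$, which implies the last assertion.
\end{proof}

\section{A weighted energy}\label{sec:energy}

This section proves Theorem~\ref{thm:main}(i), in the following form. We write
$U:=(\psi,\theta)$, and $\partial^\alpha$ denotes a derivative in $(t,x,z)$ unless
otherwise stated.

\begin{proposition}\label{pro:upper}
If $\e$ is small enough, depending only on $P$, then for every $\alpha$ there is
$C$ such that $|\partial^\alpha U|\leq Ce^{-\eta_*(x-c_*t)}$ in
$[0,+\infty)\times S$.
\end{proposition}

\noindent The bound for $x<0$ follows from the symmetry
$(\psi,\theta)(x)\mapsto(-\psi,\theta)(-x)$. We proceed in three steps.
\begin{enumerate}
\item We modify the physical energy by $O(\e)$, so that for the linearised system
its growth rate with the weight $e^{2\eta_*x}$ is exactly $2\Lambda_*$.
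\item We show that the nonlinear terms contribute $O(\e)$ times a cubic quantity.
\item We absorb this quantity by means of the second vertical mode of $\theta$.
\end{enumerate}

\subsection{A priori estimates}

The two lemmas below are proved in the appendix.

\begin{lemma}\label{lem:bounded}
Every derivative of $U$ is bounded in $[0,+\infty)\times S$. There is $t_0$,
depending on the datum, such that for $t\geq t_0$ the bound on
$\partial^\alpha U$ depends only on $P$ and $\alpha$.
\end{lemma}

\begin{lemma}\label{lem:smooth}
Let $w(x)>0$ be such that $\log w$ is $\gamma$-Lipschitz, with $\gamma<1$. Then,
for $t\geq0$, $\tau\in[1,2]$ and every $\alpha$,
$$\|w\,\partial^\alpha U(t+\tau)\|_2+\|w\,\partial^\alpha U(t+\tau)\|_\infty\leq C\|w\,(\omega,\theta)(t)\|_2.$$
For $t\geq t_0$ the constant depends only on $P$, $\gamma$ and $\alpha$. The norms
on the left are also bounded on the time interval $[0,1]$.
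\end{lemma}

\subsection{The linear terms}

Until the end of this section $\eta=\eta_*$ and $t\geq t_0$. The positive
constants $c,C$ depend only on $P$. We expand functions as
$f=\sum f_n(x)\sin nz$, and set $\hat f_n(\zeta):=\int e^{\zeta x}f_n\,dx$ and
$\hat U_n:=(\hat\psi_n,\hat\theta_n)^T$. The linearised system becomes
$$\partial_t\hat U_n=L_n\hat U_n,\qquad
L_n:=\begin{pmatrix}-Pq&PR\zeta/q\\-\zeta&-q\end{pmatrix}.$$
The eigenvector of $L_1(\zeta_*)$ associated with $\lambda(\zeta_*)$ is
$(1,-\zeta_*/(\lambda+q))^T$. We write it as $v=(1,a-b\zeta_*)^T$, with
$a,b\in\RR$, $a=O(\e)$ and $b=\frac23+O(\e)$. The functions
$$g:=\big((\partial_x+\eta)^2+k_*^2\big)\psi_1,\qquad h:=\theta_1-a\psi_1-b\psi_1'$$
measure the distance of the first mode from the marginal wave.

We split $U=U^\flat+U^\perp$, where $U^\flat:=(\psi_1,\theta_1)\sin z$. For a pair
$(\psi,\theta)$, let $[\psi,\theta]$ be the sum of the moduli of the spatial
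derivatives of $\psi$ of order at most $2$ and of $\theta$ of order at most $1$.
We define
$$V:=[U^\flat]+[U^\perp],\qquad Y:=[U^\perp]+|g|+|h|+|h'|,\qquad G:=\psi_1^2+(\psi_1')^2,$$
$$D:=\|e^{\eta x}Y\|_2,\qquad Z:=\|e^{\eta x}G\|_2.$$
We have $V\leq C(\sqrt G+Y)$, and $V,Y,G\leq C$ by Lemma~\ref{lem:bounded}.
Therefore
\begin{equation}\label{V}
\|e^{\eta x/2}V\|_4^2=\|e^{\eta x}V^2\|_2\leq C(Z+D).
\end{equation}

\begin{lemma}\label{lem:linear}
Let $\varphi:=e^{\eta x}\psi$ and $\chi:=e^{\eta x}\theta$. There is a real
quadratic form $\mathcal Q$, with coefficients $O(\e)$, such that
$$E:=\int_S\Big(\frac1P|\nabla\varphi|^2+R\chi^2\Big)+\int_\RR\mathcal Q(\varphi_1,\varphi_1',\chi_1)$$
satisfies $E'\leq2\Lambda_*E-cD^2$ along the linearised system.
\end{lemma}

\begin{proof}
Let $q_0:=n^2+k^2$ and $H_n^0:=\operatorname{diag}(q_0/P,R)$. By Plancherel's
theorem, $E$ is a fixed multiple of $\sum_n\int\hat U_n^*H_n\hat U_n\,dk$, where
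$H_n=H_n^0$ for $n\geq2$ and $H_1=H_1^0+A_1+ikA_2$. The real symmetric matrix
$A_1$ and the real antisymmetric matrix $A_2$ can be prescribed through the choice
of $\mathcal Q$. In particular, $H_1-H_1^0$ can be any Hermitian matrix at
$k=k_*$.

For $\e=\eta=0$ the matrix $H_n^0L_n$ is Hermitian. So the left eigenvector $\ell$
of $L_1(\zeta_*)$ for $\lambda(\zeta_*)$, normalised by $\ell v=v^*H_1^0v$,
satisfies $y:=\ell^*-H_1^0v=O(\e)$ and $v^*y=0$. We choose
$H_1-H_1^0=(yv^*+vy^*)/|v|^2$ at $k_*$. Then $v^*H_1(k_*)=\ell$.

We must bound $B_n:=2\Lambda_*H_n-H_nL_n-L_n^*H_n$ from below. As a Hermitian
form, it differs from
$$B_n^0:=2\begin{pmatrix}q_0^2&-iR_ck\\iR_ck&R_cq_0\end{pmatrix},\qquad
\det B_n^0=4R_c(q_0^3-R_ck^2),$$
by at most $C\e(q_0^2|\hat\psi_n|^2+q_0|\hat\theta_n|^2)$. Hence
$\hat U_n^*B_n\hat U_n\geq c(q_0^2|\hat\psi_n|^2+q_0|\hat\theta_n|^2)$, except
when $n=1$ and $k$ is in a small fixed neighbourhood of $\pm k_c$. By conjugation
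it suffices to consider the neighbourhood of $k_c$.

There $\det B_1^0$ has a nondegenerate double zero, and $B_1-B_1^0=O(\e)$ in
$C^2$. So the larger eigenvalue of $B_1$ is at least $c$, and the smaller one,
$\beta(k)$, satisfies $\beta''\geq c$. At $k=k_*$, the choice of $H_1$ gives
$$B_1v=0,\qquad v^*(\partial_kB_1)v=-2\Re\big(\ell\,(\partial_kL_1)v\big)
=-2(\ell v)\,\partial_k\Re\lambda=0.$$
Thus $\beta(k_*)=\beta'(k_*)=0$ and $\beta(k)\geq c(k-k_*)^2$. The corresponding
eigenvector is $v+O(k-k_*)$, and so
$$\hat U_1^*B_1\hat U_1\geq c\big((k-k_*)^2|\hat U_1|^2+|\hat\theta_1-(a-b\zeta)\hat\psi_1|^2\big).$$
Since $\hat g=(k_*^2-k^2)\hat\psi_1$ and
$\hat h=\hat\theta_1-(a-b\zeta)\hat\psi_1$, these lower bounds integrate to
$cD^2$.
\end{proof}

\subsection{The nonlinear terms}

\begin{proof}[Proof of Proposition \ref{pro:upper}]
Step 1. {\em The flux of energy.} The nonlinear terms in the equations for
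$\partial_t\psi$ and $\partial_t\theta$ are
$\mathcal N:=-\Delta^{-1}\operatorname{div}(\bu\omega)$ and $-J(\psi,\theta)$.
Their contribution to the derivative of the first integral in $E$ is, after
integration by parts,
$$\int_Se^{2\eta x}\Big(\frac{4\eta}P\,\psi\,\omega\,\partial_z\psi
+\frac2P(2\eta\,\partial_x\psi+3\eta^2\psi)\,\mathcal N-2\eta R\,\theta^2\partial_z\psi\Big).$$
Their contribution to the second integral is a sum of products of
$e^{\eta x}\mathcal N_1$ or $e^{\eta x}J(\psi,\theta)_1$ with
$\varphi_1,\varphi_1',\varphi_1'',\chi_1$ or $\chi_1'$. All these terms are
trilinear in $U$ and have coefficients $O(\e)$.

Each of them vanishes when the three factors are taken in $U^\flat$. Indeed
$\int_0^\pi\sin^2z\cos z\,dz=0$, and the Jacobian of two first modes is
proportional to $\sin2z$. So we may assume that one factor comes from $U^\perp$
and is bounded by $Y$. The two others are bounded by $V$. The Green function of
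$S$ decays like $e^{-|x|}$ and its gradient is locally integrable, so
$\Delta^{-1}\operatorname{div}$ is bounded on every $L^p$ with the weight
$e^{\eta'x}$, $|\eta'|\leq1/2$. H\"older's inequality with exponents $2,4,4$,
together with \eqref{V} and Lemma~\ref{lem:linear}, gives
\begin{equation}\label{E}
E'\leq2\Lambda_*E-cD^2+C\e D(Z+D).
\end{equation}

Step 2. {\em The transport of heat.} The second mode of the temperature satisfies
$$\partial_t\theta_2=\theta_2''-\frac j2+f,\qquad j:=\psi_1'\theta_1-\psi_1\theta_1',
\qquad|f|\leq C\int_0^\pi Y\,dz.$$
Here $f$ collects $-4\theta_2+\psi_2'$ and the nonlinear terms that involve
$U^\perp$. By the definitions of $g$ and $h$,
$$j=b\big((\psi_1'+\eta\psi_1)^2+k_*^2\psi_1^2\big)+\psi_1'h-\psi_1h'-b\psi_1g\geq cG-C\int_0^\pi Y\,dz.$$
Let $\mathcal I:=\int_\RR e^{2\eta x}\theta_2G$. We integrate the term $\theta_2''$
by parts and use $|G'|\leq C\int_0^\pi V^2dz$. This yields
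$$\int_\RR e^{2\eta x}G\,\partial_t\theta_2\leq-cZ^2+CD(Z+D).$$
The other part of $\mathcal I'$ is
$$\int_\RR e^{2\eta x}\theta_2\,\partial_tG
=2\int_\RR\Big(e^{2\eta x}\theta_2\psi_1-(e^{2\eta x}\theta_2\psi_1')'\Big)\partial_t\psi_1.$$
From $\partial_t\psi=P\Delta\psi+PR\Delta^{-1}\partial_x\theta+\mathcal N$ we get
$\|e^{\eta x/2}\partial_t\psi_1\|_4\leq C\|e^{\eta x/2}V\|_4$. So this part is
also at most $CD(Z+D)$, and
\begin{equation}\label{I}
\mathcal I'\leq-cZ^2+CD(Z+D).
\end{equation}

Step 3. {\em Conclusion.} We have $|\mathcal I|\leq CDZ$ and, since $G$ is
bounded, $|\mathcal I|\leq CE$. For small $\e$, the functional
$\mathcal E:=E+\e\mathcal I$ is therefore comparable to $E$. By \eqref{E},
\eqref{I} and Young's inequality,
$$\mathcal E'\leq2\Lambda_*\mathcal E-cD^2-c\e Z^2+C\e D(Z+D)\leq2\Lambda_*\mathcal E-\frac c2D^2.$$
Since $\|e^{\eta x}(\omega,\theta)\|_2^2\leq C(E+D^2)$, the integral of this norm
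squared over $[t,t+1]$ is $O(e^{2\Lambda_*t})$. We conclude by
Lemma~\ref{lem:smooth}.
\end{proof}

\section{Propagation of smallness}\label{sec:small}

Here $\e$ is fixed, small enough that $c_*\leq1$ and $s:=\eta_*/2\leq1/60$.
Constants may depend on $P$ and $R$, but not on the solution. We write $X=(t,x)$
and $\bn:=(-c_*,1)$, and we measure the solution by
$$M(t,x):=\Big(\int_Se^{-|x'-x|}\,(\omega^2+\theta^2)(t,x',z)\,dx'dz\Big)^{1/2}.$$
By Lemma~\ref{lem:smooth},
\begin{equation}\label{loc}
|\partial^\alpha U(t,x,z)|\leq C_\alpha M(t-1,x)\quad\text{for }t\geq t_0+1.
\end{equation}
Eliminating either unknown from the linear part of \eqref{RB}, we see that
$\mathcal P\psi$ and $\mathcal P\theta$ are sums of products of two derivatives of
$U$, where
$$\mathcal P:=(\partial_t-P\Delta)(\partial_t-\Delta)\Delta-PR\,\partial_{xx}.$$

\subsection{A Carleman estimate}

\begin{lemma}\label{lem:carleman}
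There are $\gamma\in(0,1/2)$ and $C$ with the following property. Let
$\xi\in\RR^2$, $H>0$ and $r\geq1$ satisfy $|\xi-s\bn|\leq\gamma$ and
$Hr\leq\gamma$, and set
$$Q(X):=\xi\cdot X+\frac H2\big((\bn\cdot X)^2-\gamma|X|^2\big).$$
Then $H\|e^Qf\|_2^2\leq C\|e^Q\mathcal Pf\|_2^2$ for every smooth $f(X,z)$ that is
odd and $2\pi$-periodic in $z$ and vanishes for $|X|\geq r$.
\end{lemma}

\begin{proof}
It suffices to treat each mode $\sin nz$, with constants independent of $n$. On
this mode $\mathcal P$ acts as $p(\partial_t,\partial_x)$, where
$p(\lambda,-\zeta)=-F_n(\lambda,\zeta)$. We use orthonormal coordinates in
$\RR^2$ whose first axis is along $\bn$, and write $p^{(\alpha)}$ for the
derivatives of the polynomial $p$. We claim that
\begin{equation}\label{symbol}
|p|^2+|p^{(1,0)}|^2\geq c_1\sum_\alpha|p^{(\alpha)}|^2\quad\text{on }-s\bn+i\RR^2,
\end{equation}
with $c_1>0$. On this set $\lambda=c_*s+i\tau$ and $\zeta=s+ik$. If
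$|\tau|+n^2+k^2$ is large, then $|p|$ is comparable to
$(|\tau|+n^2+k^2)^2(n^2+k^2)$, and this quantity dominates every $p^{(\alpha)}$.
By compactness, it remains to exclude a common zero of $p$ and $p^{(1,0)}$. At
such a point $\Re\lambda>0$, so up to conjugation $\lambda=\lambda(\zeta)$ with
$k\in K$. The vanishing of $p^{(1,0)}$ then means that $\lambda'(\zeta)=c_*$. As
this number is real, $k=k(s)$ and $\Re\lambda=\Lambda(s)>c_*s$, a contradiction.

The Hessian of $Q$ is diagonal, with entries $b_1=H(|\bn|^2-\gamma)\geq H/2$ and
$b_2=-\gamma H$. Let $v:=e^Qf$. Tr\`eves' identity (see \cite[Section 17.2]{Ho})
states that
$$\|e^Qp(\partial)f\|_2^2=\sum_\alpha\frac{(2b)^\alpha}{\alpha!}\,y_\alpha^2,\qquad
y_\alpha:=\|p^{(\alpha)}(\partial-\nabla Q)^*v\|_2.$$
It follows from the relations $[a_i^*,a_j]=2b_i\delta_{ij}$ for
$a_j:=\partial_j-\partial_jQ$. The coefficients for $\alpha=0$ and $\alpha=(1,0)$
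are at least $H$, and all the others are $O(\gamma H)$.

Let $T_\alpha:=p^{(\alpha)}(\partial-s\bn)^*$,
$N^2:=\sum_\alpha\|T_\alpha v\|_2^2$ and $\tilde Q:=Q-s\bn\cdot X$. Then
$y_\alpha=\|e^{-\tilde Q}T_\alpha(e^{\tilde Q}v)\|_2$. All the derivatives of
$\tilde Q$ are $O(\gamma)$ for $|X|\leq r$, so Leibniz' formula gives
$y_\alpha=\|T_\alpha v\|_2+O(\gamma N)$. By \eqref{symbol} and Plancherel's
theorem,
$$\|e^Qp(\partial)f\|_2^2\geq H(c_1-C\gamma)N^2.$$
Finally $\partial_\lambda^2\partial_\zeta^2F_n=-4$, so $\|v\|_2\leq CN$. We
conclude by taking $\gamma$ small.
\end{proof}

\subsection{The sliding argument}

\begin{proposition}\label{pro:small}
There are $\delta_0,\e_0,\varrho_0>0$ with the following property. Let
$B\subset\{t\geq t_0+2\}$ be a closed disc with centre $X_0$ and radius
$\varrho\geq\varrho_0$. If
$$M\leq\delta_0\quad\text{and}\quad M(X)\leq e^{-2s\,\bn\cdot(X-X_0)+\e_0\varrho}\quad\text{in }B,$$
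then $M(X_0)\leq e^{-\e_0\varrho}$.
\end{proposition}

\begin{proof}
We translate $X_0$ to the origin. We shall choose first a small $\nu\leq s/10$,
then a large $y_0\geq\nu^{-2}$. Set $\delta_0:=e^{-4sy_0}$, $\e_0:=s\nu^2/16$ and
$\varrho_0:=2y_0/\nu^2$. For $b\leq\nu^2\varrho/2$ we define
$$\phi_b(X):=\bn\cdot X-\frac{\nu^2|X|^2}\varrho+b,\qquad
\Gamma(y):=sy-\sqrt y+\frac{\nu y^2}\varrho\quad\text{for }y\geq y_0,$$
and $\Gamma(y):=\Gamma(y_0)$ for $y\leq y_0$. In $B$ we have
$\phi_b\leq2\varrho$ and $|\nabla\phi_b|\leq2$. On $[y_0,2\varrho]$, both
$\Gamma'(y)$ and $\Gamma(y)/y$ are within $5\nu\leq s/2$ of $s$.

Step 1. {\em The contact point.} The inequality $M<e^{-\Gamma(\phi_b)}$ holds in
$B$ when $b$ is very negative. If it holds for $b=\nu^2\varrho/2$, then
$M(0)\leq e^{-s\nu^2\varrho/4}$ and we are done. Otherwise there are $b$ and
$X^*=(t^*,x^*)\in B$ such that $M\leq e^{-\Gamma(\phi_b)}$ in $B$, with equality
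at $X^*$. Let $y:=\phi_b(X^*)$. The choice of $\delta_0$ forces $y>2y_0$.
Moreover $|X^*|<3\varrho/4$. Indeed, otherwise
$\bn\cdot X^*\geq y+\nu^2\varrho/16$, and the second hypothesis gives
$M(X^*)\leq e^{-2sy}<e^{-\Gamma(y)}$.

Set $M^*:=M(X^*)=e^{-\Gamma(y)}$ and $\Psi:=\Gamma(\phi_b)-\Gamma(y)$. Then $\Psi$
is $3s$-Lipschitz and $M\leq M^*e^{-\Psi}$ in $B$.

Step 2. {\em The solution is $o(M^*)$ near $X^*$.} Let $r:=y^{7/8}$ and
$H:=\Gamma''(y)=\frac14y^{-3/2}+2\nu/\varrho$, so that
$$Hr\leq y^{-1/8},\qquad Hr^2\geq\tfrac14y^{1/4}.$$
For large $y_0$, the disc $B_{r+1}(X^*)$ is contained in $B$, and
$|\phi_b-y|\leq2(r+1)\leq y/2$ there. Using $\nu^2/\varrho\leq\nu H$, we find in
this disc
$$\nabla\Psi(X^*)=s\bn+O(\nu),\qquad
\nabla^2\Psi=H\big(\bn\otimes\bn+O(\nu+y^{-1/8})\big).$$
We fix $\nu$ small and take $y_0$ large. Then Lemma~\ref{lem:carleman} applies with
$\xi=\nabla\Psi(X^*)$, and
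$$\Psi(X^*+X)\geq Q(X)+\frac{\gamma H}4|X|^2\quad\text{for }|X|\leq r.$$
By \eqref{loc}, every derivative of $U$ is $O(M^*e^{-\Psi})$ in $B_r(X^*)$, and is
also $O(e^{-sy/4})$. Hence $\mathcal PU=O(M^*e^{-\Psi}e^{-sy/4})$ there. We
multiply $\psi$ and $\theta$ by a cut-off that is supported in $B_r(X^*)$, equals
$1$ in $B_{r/2}(X^*)$ and has bounded derivatives. Lemma~\ref{lem:carleman} gives
$$\|e^{Q(\cdot-X^*)}U\|_{L^2(B_{r/2}(X^*)\times(0,\pi))}
\leq CM^*\,rH^{-1/2}\big(e^{-sy/4}+e^{-\gamma y^{1/4}/64}\big).$$
Since $rH^{-1/2}\leq2y^2$, the right-hand side is $o(M^*)$ as $y_0\to+\infty$,
uniformly in $\varrho$. On any disc of fixed radius about $X^*$, the weight $Q$
and all the derivatives of $U/M^*$ are bounded. By interpolation,
$|\omega|+|\theta|=o(M^*)$ uniformly on such a disc.

Step 3. {\em Contradiction.} We claim that, for all $x$,
$$(|\omega|+|\theta|)(t^*,x,z)\leq CM^*e^{|x-x^*|/4}.$$
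If $(t^*-1,x)\in B$, this follows from \eqref{loc} and the Lipschitz bound on
$\Psi$. If not, then $|x-x^*|\geq\varrho/5$, and it follows from
Lemma~\ref{lem:bounded} because $M^*\geq e^{-3s\varrho}\geq e^{-\varrho/20}$. We
now split the integral defining $M(X^*)^2$ at $|x-x^*|=l$, and obtain
$1\leq o(1)+Ce^{-l/2}$. This is absurd if $l$, and then $y_0$, are large.
\end{proof}

\section{Proof of the lower bound}\label{sec:spreading}

By symmetry it is enough to consider the front that moves to the right. We assume
that $m_+\neq0$.

\subsection{Growth in weighted norms}

For $0<\eta<1$ we set
$$\sigma(\eta):=\max\Big(0,\ \limsup_{t\to+\infty}\frac1t\log\|e^{\eta x}(\omega,\theta)(t)\|_2\Big).$$
This function is finite by Lemma~\ref{lem:smooth} and convex by H\"older's
inequality, hence continuous. By the same lemma, every Sobolev norm of
$e^{\eta x}U$ grows with exponent at most $\sigma(\eta)$.

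\begin{lemma}\label{lem:sigma}
We have $\sigma(\eta)\leq c_*\eta$ on $(0,\eta_*]$ and
$\sigma(\eta)\leq\Lambda(\eta)$ on $(0,\eta_0]$. With $C$ depending only on $P$,
\begin{equation}\label{sigma}
\sigma(\eta)\leq11d\eta^2+C\e^2\quad\text{on }(0,1/2].
\end{equation}
For $0<\eta<1$, every Sobolev norm of $e^{\eta x}U^\perp$ grows with exponent at
most $2\sigma(\eta/2)$.
\end{lemma}

\begin{proof}
The first bound follows from Proposition~\ref{pro:upper} and
Lemma~\ref{lem:bounded} when $\eta<\eta_*$, and by continuity at $\eta_*$. In the
variables $(\hat\omega_n,\hat\theta_n)$, the linearised system is given by
$2\times2$ matrices that are dissipative when $n+|k|$ is large. So, in every
Sobolev space with weight $e^{\eta x}$, the linear semigroup has norm at most
$C_\eta(1+t)e^{\overline\Lambda(\eta)t}$. On the modes $n\geq2$ its norm is at
most $C_\eta(1+t)$, by Lemma~\ref{lem:crude}. The quadratic terms grow in these
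spaces with exponent at most $2\sigma(\eta/2)$. Duhamel's formula gives the last
assertion, as well as
$$\sigma(\eta)\leq\max\big(\overline\Lambda(\eta),\,2\sigma(\eta/2)\big).$$
Since $\Lambda(\eta)/\eta$ increases from $c_*$ on $[\eta_*,\eta_0]$, induction on
dyadic intervals yields $\sigma\leq\Lambda$ there. Then \eqref{sigma} follows from
Lemma~\ref{lem:crude}, after a number of further doublings that depends only on
$\eta_0$.
\end{proof}

\subsection{The leading edge}

\begin{proposition}\label{pro:edge}
If $\e$ is small enough, depending only on $P$, there are points
$x_t=c_*t+o(t)$ such that $M(t,x_t)\geq e^{-o(t)}$ as $t\to+\infty$.
\end{proposition}

\begin{proof}
Step 1. {\em The amplitude of the solution on a wave.} Let $N_1(t,\zeta)$ and
$N_2(t,\zeta)$ be the transforms of the first modes of $-J(\psi,\omega)$ and
$-J(\psi,\theta)$. The interaction of $U^\flat$ with itself does not contribute to
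them. So, for $0<\eta=\Re\zeta<3/2$,
$$|N_1|+|N_2|\leq C\|e^{\eta x/3}U\|_{H^3}\,\|e^{2\eta x/3}U^\perp\|_{H^3}.$$
By Lemma~\ref{lem:sigma}, $N_1$ and $N_2$ are holomorphic in this strip and grow
with exponent at most $3\sigma(\eta/3)$, locally uniformly in $\zeta$. Let
$\Sigma$ be the set of pairs $(\zeta,\lambda)$ such that $\lambda$ is a simple
root of $F_1(\cdot,\zeta)$ and
$$\zeta\neq1,\qquad0<\Re\zeta<3/2,\qquad\Re\lambda>3\sigma(\Re\zeta/3).$$
It is a Riemann surface with local coordinate $\zeta$. With
$\beta:=-PR\zeta/(\lambda+q)$, the function
$$\Phi(\zeta,\lambda):=(\hat\omega_1+\beta\hat\theta_1)(0,\zeta)
+\int_0^{+\infty}e^{-\lambda t}(N_1+\beta N_2)(t,\zeta)\,dt$$
is holomorphic on $\Sigma$. For $\Re\zeta<1$, system \eqref{RB} gives
$$\partial_t\hat\omega_1=-Pq\hat\omega_1-PR\zeta\hat\theta_1+N_1,\qquad
\partial_t\hat\theta_1=\frac\zeta q\hat\omega_1-q\hat\theta_1+N_2.$$
By \eqref{disp}, $(1,\beta)$ is a left eigenvector of the linear part for the
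eigenvalue $\lambda$. Thus, at the points of $\Sigma$ where $\Re\zeta<1$,
\begin{equation}\label{limit}
\Phi(\zeta,\lambda)=\lim_{t\to+\infty}e^{-\lambda t}(\hat\omega_1+\beta\hat\theta_1)(t,\zeta).
\end{equation}

Step 2. {\em The real waves.} For real $\zeta>1$, the larger root $\lambda$ of
$F_1(\cdot,\zeta)$ is real and simple, and it increases with $R$. As
$\zeta\to1^+$ we have $\lambda\to+\infty$ and $q=O(\lambda^{-2})$, so that
$(\zeta,\lambda)\in\Sigma$. Since $\psi_0$ is compactly supported,
$\hat\omega_1(0,\zeta)=-q\hat\psi_1(0,\zeta)=O(\lambda^{-2})$. Also
$\lambda\beta\to-PR$. It follows that
\begin{equation}\label{pole}
\lambda\,\Phi(\zeta,\lambda)\longrightarrow-PR\,\hat\theta_1(0,1)+N_1(0,1)=\frac2\pi m_+\neq0.
\end{equation}

Step 3. {\em Continuation to the complex waves.} We show that the points
$(\zeta,\lambda(\zeta))$, with $\zeta=\eta+ik(\eta)$ and
$\eta_*<\eta\leq\eta_0$, lie in the same component of $\Sigma$ as the real waves
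of Step 2. They belong to $\Sigma$, because $3\sigma(\eta/3)<\Lambda(\eta)$ by
Lemma~\ref{lem:sigma} and the strict monotonicity of $\Lambda(\eta)/\eta$.

Take the curve $\zeta(\mu)$ of Lemma~\ref{lem:branch}, which does not depend on
$\e$. Choose $\mu_0$ with $\Re\zeta(\mu_0)=\eta_0$. Choose $\mu_1>\mu_0$ such
that, for $\mu\geq\mu_1$, $\zeta(\mu)$ is real and $d\mu$ is the larger root for
$R=R_c$. On $[\mu_0,\mu_1]$, the simple root $d\mu$ perturbs into a simple root
$d\mu+O(\e^2)$ for $R=R_c+\e^2$. For $\mu\geq\mu_1$ we continue with the larger
root, which is at least $d\mu$. Along the resulting path, with
$\eta=\Re\zeta(\mu)$, we infer from \eqref{branch} and \eqref{sigma} that
$$\Re\lambda-3\sigma(\eta/3)\geq4d\eta^2-\frac{11}3d\eta^2-C\e^2.$$
As $\eta$ is bounded away from $0$ for $\mu\geq\mu_0$, the path lies in $\Sigma$
for small $\e$. Its initial point has $\Re\zeta=\eta_0$, $\Im\zeta\geq0$ and
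$\Re\lambda>0$, so it is on the branch $\lambda(\zeta)$ of
Section~\ref{sec:crit}. We join it to $\eta_0+ik(\eta_0)$ by a vertical segment.
On this segment $\Re\lambda$ increases, by concavity, so we stay in $\Sigma$.

Step 4. {\em Conclusion.} By \eqref{pole}, $\Phi$ is not identically zero on this
component, and its zeros there are isolated. So, for $\eta\in(\eta_*,\eta_0)$,
there are $k$ arbitrarily close to $k(\eta)$ at which $\Phi$ does not vanish. Then
\eqref{limit} implies
\begin{equation}\label{L1}
\liminf_{t\to+\infty}\frac1t\log\int_Se^{\eta x}(|\omega|+|\theta|)\geq\Lambda(\eta).
\end{equation}
Take $\eta=\eta_*+h$ with $h>0$ small, and let $c_h:=\Lambda'(\eta+h)$. By
Proposition~\ref{pro:upper}, the part of the integral where $x\leq c_*t$ grows
with exponent at most $c_*\eta<\Lambda(\eta)$. By Lemma~\ref{lem:sigma} and the
Cauchy--Schwarz inequality, the part where $x\geq c_ht$ grows with exponent at most
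$\Lambda(\eta+h)-hc_h<\Lambda(\eta)$. So \eqref{L1} holds for the integral over
$c_*t\leq x\leq c_ht$, and therefore
$$\liminf_{t\to+\infty}\frac1t\log\max_{c_*t\leq x\leq c_ht}M(t,x)\geq\Lambda(\eta)-\eta c_h.$$
As $h\to0$, we have $c_h\to c_*$ and the right-hand side tends to $0$. A diagonal
argument provides $x_t$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (i) was proved in Section~\ref{sec:energy}. For (ii), fix $\rho\in(0,1)$. Let
$B$ be the disc with centre $X_0=(T,x_T)$ and radius $\rho T/4$. Since $2s=\eta_*$
and $\bn\cdot X_0=o(T)$, Proposition~\ref{pro:upper} gives
$$M(X)\leq e^{-2s\,\bn\cdot(X-X_0)+o(T)}\quad\text{in }B.$$
If $M\leq\delta_0$ in $B$ and $T$ is large, Proposition~\ref{pro:small} yields
$M(X_0)\leq e^{-\e_0\rho T/4}$. This contradicts Proposition~\ref{pro:edge}. Hence
$M(X)>\delta_0$ at some point $X\in B$.

It remains to pass from $M$ to the velocity. There are $\delta,l>0$, depending
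only on $P$ and $R$, such that $M(X)>\delta_0$ and $t\geq t_0+l$ imply
$|\bu|\geq\delta$ somewhere in $B_l(X)\times(0,\pi)$. Indeed, otherwise
Lemma~\ref{lem:bounded} would give a sequence of translated solutions converging
to a bounded solution on $\RR\times S$, with $\bu\equiv0$ and
$M(0,0)\geq\delta_0$. Its temperature would be a bounded entire solution of the
heat equation with Dirichlet conditions, hence zero, which is a contradiction.
This proves (ii).

By (i), $I_\delta(t)\subset[-c_*t-C,c_*t+C]$. By (ii) with $T=at$, for any fixed
$a\in(0,1)$, the distance from $\pm ac_*$ to $\frac1tI_\delta(t)$ tends to $0$.
This proves (iii).
\end{proof}

\section*{Appendix: the a priori estimates}

\begin{proof}[Proof of Lemma \ref{lem:bounded}]
The total temperature $\theta-z$ solves $\partial_tf+\bu\cdot\nabla f=\Delta f$,
with boundary values $0$ and $-\pi$. So $(\theta-z)^+$ and $(z-\pi-\theta)^+$ are
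subsolutions that vanish on $\partial S$, and they are bounded by $|\theta|$. By
the maximum principle, they are at most $\|\theta_0\|_\infty$. By Nash's argument
\cite{Na}, in which a divergence-free drift plays no role, they are at most
$Ct^{-1/2}\|\theta_0\|_2$. Thus $\theta$ is bounded, and $|\theta|\leq4$ for large
$t$.

For the vorticity we use a weight whose slope depends on the solution, a device
due to Zelik \cite{Ze}. Let $w:=\exp(-\gamma\sqrt{1+(x-x_0)^2})$ with
$0<\gamma\leq1$, so that $|w'|\leq\gamma w$ and $|w''|\leq2\gamma w$. Multiplying
the first equation of \eqref{RB} by $w\omega^3$, we get
$$\frac14\frac d{dt}\int_Sw\omega^4\leq-2P\int_Sw\omega^2|\nabla\omega|^2
+\frac\gamma4(\|\bu\|_\infty+2P)\int_Sw\omega^4+C\int_Sw(\theta^2\omega^2+|\theta||\omega|^3).$$
Poincar\'e's inequality in $z$ gives
$\int w\omega^4\leq4\int w\omega^2|\nabla\omega|^2$. On a time interval where
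$\|\bu\|_\infty\leq A$, we take $\gamma:=P/(2A+4P)$ and obtain
$$\frac d{dt}\int_Sw\omega^4\leq-P\int_Sw\omega^4+C(1+A)\|\theta\|_\infty^4.$$
On the other hand, the Green function of $S$ gives
$\|\bu\|_\infty^4\leq C\sup_{x_0}\int w\omega^4$. Let first $A$ be the supremum of
$\|\bu\|_\infty$ on $[0,T]$. Then $A^4\leq C'(1+A)$, where $C'$ depends on the
datum but not on $T$. So $\bu$ is bounded. Let next
$A:=1+\limsup_{t\to+\infty}\|\bu\|_\infty$. Then $(A-1)^4\leq C(1+A)$, where $C$
depends only on $P$.

We now have bounds on $\bu$, on $\theta$, and on $\omega$ in $L^4$ of each unit
cell. After odd reflection in $z$, we apply interior parabolic estimates
alternately to $\theta$ and $\omega$, and elliptic estimates to $\psi$. This
bounds all the derivatives.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:smooth}]
After mollifying $\log w$, we may assume that its derivatives are bounded. We may
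also assume that $w$ is bounded, by replacing it first with $\min(w,j)$ and
letting $j\to+\infty$ at the end. The Green function of $S$ decays like $e^{-|x|}$
and $\gamma<1$. So $\Delta^{-1}$ maps $H^i$ into $H^{i+2}$ with the weight $w$,
for functions that are odd in $z$. We regard \eqref{RB} as a linear parabolic
system for $(\omega,\theta)$. Its drift $\bu$ has bounded derivatives, by
Lemma~\ref{lem:bounded}, and its lower order terms are $\partial_x\theta$ and
$\partial_x\Delta^{-1}\omega$. The usual energy estimates for $w\omega$ and
$w\theta$ bound all their Sobolev norms at time $t+\tau$ by their $L^2$ norms at
time $t$. On $[0,1]$ they bound these norms in terms of the datum. The time
derivatives are given by the equations, and the $L^\infty$ bounds by Sobolev's
embedding.
\end{proof}

\end{document}
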